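\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ch}{\mathit{ch}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}

\title{\textbf{Exact Bounds for Distance-Two List Colouring\\
of Graphs on Surfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let every vertex $v$ of a graph be given a set $\Sigma(v)$ of at most $\beta$
of its neighbours. A $\Sigma$-colouring is a proper colouring that repeats no
colour inside any $\Sigma(v)$. Amini, Esperet and Van den Heuvel showed that on
a fixed surface such a colouring exists from any lists of size
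$\frac32\beta+o(\beta)$. We prove that for large $\beta$ the exact answer is
$\lceil\frac32\beta\rceil+1$. The same proof gives the list versions of
Wegner's Conjecture and of Borodin's Cyclic Colouring Conjecture, on every
surface, for large maximum degree and large maximum face order, respectively.

We also show that once more than $(\frac54+\eps)\beta$ colours are needed, the
number required equals the size of the largest clique of conflicting vertices,
and exceeds it by at most one for list colouring. All these bounds are best
possible. The results on $\Sigma$-colouring hold for all graphs without a
$K_{3,t}$-minor.
\end{abstract}

\section{Introduction}

Graphs in this paper are finite and simple; multigraphs may have parallel edges
but no loops. We write $N_G(v)$ for the neighbourhood of a vertex $v$ in a
graph $G=(V,E)$.

The following notions are due to Amini, Esperet and Van den Heuvel~\cite{AEH}.
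A \emph{$\Sigma$-system} specifies a set $\Sigma(v)\subseteq N_G(v)$ for every
vertex $v$, and its \emph{width} $\Delta(G;\Sigma)$ is the largest size of
these sets. Say that two vertices \emph{conflict} if they are adjacent or
belong to a common set $\Sigma(v)$. A \emph{$\Sigma$-colouring} gives different
colours to conflicting vertices. The chromatic number, list chromatic number
and clique number of the conflict graph are denoted by $\chi(G;\Sigma)$,
$\ch(G;\Sigma)$ and $\omega(G;\Sigma)$.

The main theorem of~\cite{AEH} says that
$\ch(G;\Sigma)\le(\frac32+o(1))\,\Delta(G;\Sigma)$ for graphs embeddable in a
fixed surface. Its authors expected more to be true.

\begin{conjecture}[Amini, Esperet \& Van den Heuvel~\cite{AEH}]\label{con}
For suitable constants $c_1,c_2,c_3$, every planar graph $G$ with a
$\Sigma$-system of width $\beta$ satisfies
$\chi(G;\Sigma)\le\lfloor\frac32\beta\rfloor+c_1$ and
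$\ch(G;\Sigma)\le\lfloor\frac32\beta\rfloor+c_2$, and, if $\beta\ge c_3$, also
$\ch(G;\Sigma)\le\lfloor\frac32\beta\rfloor+1$.
\end{conjecture}

Our first result removes the error term. A graph embeddable in a surface of
Euler genus $g$ has no $K_{3,2g+3}$-minor, so the result applies to every
surface. Throughout, $\beta$ is an integer.

\begin{theorem}\label{th1}
For every $t\ge3$ there is a $\beta_t$ such that the following holds for all
$\beta\ge\beta_t$. If $G$ has no $K_{3,t}$-minor and $\Sigma$ has width at most
$\beta$, then $\ch(G;\Sigma)\le\lceil\frac32\beta\rceil+1$.
\end{theorem}

Our second result shows that, well below this bound, cliques are essentially
the only obstruction.

\begin{theorem}\label{th2}
For every $t\ge3$ and $\eps>0$ there is a $\beta_{t,\eps}$ such that the
following holds for all $\beta\ge\beta_{t,\eps}$. If $G$ has no $K_{3,t}$-minor
and $\Sigma$ has width at most $\beta$, then
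\begin{align*}
\chi(G;\Sigma)&\le\max\bigl\{\omega(G;\Sigma),\,(\tfrac54+\eps)\beta\bigr\},\\
\ch(G;\Sigma)&\le\max\bigl\{\omega(G;\Sigma)+1,\,(\tfrac54+\eps)\beta\bigr\}.
\end{align*}
\end{theorem}

The bound in Theorem~\ref{th1}, the constant $\frac54$, and the term $+1$ in
Theorem~\ref{th2} are all best possible, already in the plane.

\begin{theorem}\label{th3}
There are planar graphs $G$ with a $\Sigma$-system of width $\beta$ such that
\begin{itemize}
\item[(a)] $\omega(G;\Sigma)=\lceil\frac32\beta\rceil+1$, for every
$\beta\ge3$;
\item[(b)] $\omega(G;\Sigma)=\beta+1$ and $\chi(G;\Sigma)\ge\frac54\beta$, for
every even $\beta\ge2$;
\item[(c)] $\ch(G;\Sigma)>\omega(G;\Sigma)=\frac32(\beta-1)$, for every odd
$\beta\ge5$.
\end{itemize}
\end{theorem}

This settles Conjecture~\ref{con}. Its first two inequalities follow from
Theorem~\ref{th1}, applied with $t=3$ and with $\max\{\beta,\beta_3\}$ in place
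of $\beta$. The third is true for large even $\beta$, and false for every odd
$\beta\ge3$.

Section~\ref{sec-proof} derives all our upper bounds from two lemmas, which are
proved in Section~\ref{sec-lemmas}. The examples for Theorem~\ref{th3} are in
Section~\ref{sec-ex}. Section~\ref{sec-concl} compares the method with earlier
ones and lists some questions. First we describe the two classical special
cases. In each of them the proof gives the exact bound that was conjectured.

\subsection{Squares of Graphs}

When $\Sigma\equiv N_G$, the conflict graph is the \emph{square} $G^2$.
Wegner~\cite{Weg} conjectured that $\chi(G^2)\le\lfloor\frac32\Delta\rfloor+1$
for planar graphs of maximum degree $\Delta\ge8$, and showed that this value is
attained. Molloy and Salavatipour~\cite{MS} obtained the bound
$\lceil\frac53\Delta\rceil+78$. Havet, Van den Heuvel, McDiarmid and
Reed~\cite{HHMR} proved $\ch(G^2)\le(\frac32+o(1))\Delta$ for graphs without a
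$K_{3,t}$-minor, and conjectured that Wegner's bound holds for list colouring
of planar graphs.

Very recently, Lu and Wang~\cite{LW} proved Wegner's Conjecture for all
sufficiently large $\Delta$. Their theorem concerns ordinary colourings of
squares of planar graphs. For lists, for other surfaces, and for general
$\Sigma$-systems, we know of no improvement on the asymptotic bounds
of~\cite{AEH,HHMR}. The next result contains the theorem of Lu and Wang, and
proves the conjecture from~\cite{HHMR} for large $\Delta$.

\begin{theorem}\label{th-sq}
Fix $t\ge3$. If $G$ has no $K_{3,t}$-minor and its maximum degree $\Delta$ is
sufficiently large, then $\ch(G^2)\le\lfloor\frac32\Delta\rfloor+1$.
\end{theorem}

By Theorem~\ref{th2}, for large $\Delta$ such graphs also satisfy
$\chi(G^2)=\omega(G^2)$ whenever $\chi(G^2)>(\frac54+\eps)\Delta$.

\subsection{Cyclic Colourings}\label{sub-cyc}

In a \emph{cyclic colouring} of an embedded graph, introduced by Ore and
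Plummer~\cite{OP}, the vertices on each face get distinct colours. Let
$\Delta^*$ be the largest number of vertices on a face. Borodin~\cite{Bor}
conjectured that $\lfloor\frac32\Delta^*\rfloor$ colours suffice for plane
graphs, which would be tight. The conjecture is known for $\Delta^*=3$ (the
Four Colour Theorem), $\Delta^*=4$~\cite{Bor} and $\Delta^*=6$~\cite{HK}. The
general bounds are $\lceil\frac53\Delta^*\rceil$, due to Sanders and
Zhao~\cite{SZ}, and $(\frac32+o(1))\Delta^*$, from~\cite{AEH}.

\begin{theorem}\label{th-cyc}
Fix a surface. If a graph is embedded in it with $\Delta^*$ sufficiently large,
then it has a cyclic colouring from any lists of size
$\lfloor\frac32\Delta^*\rfloor$.
\end{theorem}

As in~\cite{AEH}, this is a $\Sigma$-colouring problem of width $\Delta^*$ on
the same surface. Put a new vertex in each face, join it to the vertices of
that face, and let these be its $\Sigma$-set. The old vertices get empty
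$\Sigma$-sets, and the new vertices get arbitrary lists.

\section{Proof of the Upper Bounds}\label{sec-proof}

For $x\in V$ put $K_x=\Sigma(x)\cup\{x\}$. For a set $T$ of three vertices, let
$Q_T$ consist of the vertices lying in at least two of the sets $K_x$,
$x\in T$. Both $K_x$ and $Q_T$ are cliques of the conflict graph, and
$|Q_T|\le\frac32(\Delta(G;\Sigma)+1)$. We will prove the following.

\begin{proposition}\label{main}
Fix $t\ge3$ and $0<\eps\le\frac1{10}$, and let $\beta$ be sufficiently large.
Let $G$ have no $K_{3,t}$-minor, let $\Sigma$ have width at most $\beta$, and
give each vertex $v$ a list $L(v)$ of exactly $\ell$ colours, where
$(\frac54+\eps)\beta\le\ell\le2\beta$. Then $G$ has a $\Sigma$-colouring from
these lists in each of the following cases.
\begin{itemize}
\item[(C1)] All lists are equal, and $|Q_T|\le\ell$ for all $T$.
\item[(C2)] $|Q_T|<\ell$ for all $T$.
\item[(C3)] $\ell=\lfloor\frac32(\beta+1)\rfloor=\lceil\frac32\beta\rceil+1$.
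\item[(C4)] $\ell=\lfloor\frac32\beta\rfloor+1$ and $\Sigma\equiv N_G$.
\item[(C5)] $\ell=\lfloor\frac32\beta\rfloor$, and no vertex $v$ with
$\Sigma(v)\ne\varnothing$ belongs to any set $\Sigma(x)$.
\end{itemize}
\end{proposition}

Cases (C3), (C4) and (C5) give Theorems~\ref{th1}, \ref{th-sq}
and~\ref{th-cyc}. Theorem~\ref{th2} follows from (C1) and (C2), applied with a
smaller $\eps$ and the least admissible $\ell$.

From now on we use the setting of the proposition. All constants, including
those implicit in $O(\cdot)$, depend only on $t$ and $\eps$.

\subsection{Graphs without a $K_{3,t}$-Minor}

Given a linear order $<$ on $V$, let $W(v)$ be the set of vertices $w$ for
which some walk of length at most $10$ from $v$ to $w$ has $w$ as its smallest
vertex. These sets define the weak $10$-colouring number of Kierstead and
Yang~\cite{KY}.

\begin{theorem}[Van den Heuvel \emph{et al.}~\cite{HOQRS}]
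If $G$ has no $K_n$-minor, $n\ge4$, then $V$ has an order in which
$|W(v)|\le21(n-3)\binom{n+8}{10}$ for all $v$.
\end{theorem}

Our graph has no $K_{t+3}$-minor, so we can fix an order and a constant $C$
with $|W(v)|\le C$ for all $v$. We also need the following observation.

\begin{lemma}\label{ball}
Let $u,v,z$ be distinct vertices and $r\ge1$. At most $rt$ common neighbours of
$u$ and $v$ lie within distance $r$ of $z$ in $G-\{u,v\}$.
\end{lemma}

\begin{proof}
In a breadth-first search tree of $G-\{u,v\}$ rooted at $z$, take the smallest
subtree containing $z$ and these common neighbours. Its leaves other than $z$
are adjacent to $u$ and $v$. If there were $t$ such leaves, contracting the
rest of the subtree would give a $K_{3,t}$-minor. So the subtree has at most
$1+r(t-1)$ vertices.
\end{proof}

\subsection{Hubs and Heavy Triples}

For a vertex $y$, let $h(y)$ consist of the two smallest elements of
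$\{x\mid x<y,\ y\in\Sigma(x)\}$, or of all its elements if there are fewer than
two. We call these the \emph{hubs} of $y$. A vertex is a hub of at most $\beta$
vertices. It helps to think of a vertex with two hubs as an edge joining them.

Put $S_x=\{y\in K_x\mid x\notin h(y)\}$, and note that $x\in S_x$. If
$y\in S_x$ and $y\le x$, then $y\in W(x)$. If $y\in S_x$ and $y>x$, then $y$
has two hubs smaller than $x$, and both lie in $W(x)$. Three vertices have
fewer than $t$ common neighbours, so $|S_x|\le C+tC^2$.

For a triple $T$ of vertices, let $E_T$ be the set of vertices with two hubs in
$T$. Then $E_T\subseteq Q_T$, and $E_T$ splits into three \emph{sides}
according to the pair of hubs. Call $T$ \emph{heavy} if $|E_T|>\frac54\beta$.
For a heavy $T$ and $x\in T$, define $p_x$ by saying that $x$ is a hub of
exactly $\beta-p_x$ vertices of $E_T$. Then $p_x\ge0$ and
\begin{equation}\label{eq-p}
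\sum_{x\in T}p_x=3\beta-2|E_T|<\tfrac12\beta .
\end{equation}
Each side has at least $|E_T|-\beta>\frac14\beta$ vertices. A
\emph{transversal} of $T$ is a triple $(y_x)_{x\in T}$ of vertices with
$h(y_x)=T\sm\{x\}$.

Distinct heavy triples $T,T'$ are disjoint. Indeed, if $T\cap T'=\{x\}$, then
by~\eqref{eq-p} the vertex $x$ is a hub of more than $\frac12\beta$ vertices in
each of the disjoint sets $E_T$ and $E_{T'}$. If $T\cap T'=\{u,v\}$, then every
vertex of $E_T\cup E_{T'}$ has $u$ or $v$ as a hub, and every vertex of
$E_T\cap E_{T'}$ has both, so $|E_T|+|E_{T'}|\le2\beta$. Both are impossible.
\emph{From here on, $T$ and $T'$ denote heavy triples.}

A \emph{node} is a heavy triple, or a singleton $\{x\}$ with $x$ in no heavy
triple. The nodes partition $V$. For a node $\nu$, put
$K_\nu=\bigcup_{x\in\nu}K_x$ and $S_\nu=\bigcup_{x\in\nu}S_x$, so that
$|S_\nu|\le\sigma$, where $\sigma=3(C+tC^2)$. A vertex is \emph{ordinary} if it
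has at least one hub and lies in no set $E_T$. An ordinary vertex has at most
one hub in each node.

The \emph{terminals} of $T$ are the vertices of $S_T\sm Q_T$. Each lies in
exactly one of the sets $K_x$, $x\in T$. If $x\in T$ and $y\in K_x\sm S_T$,
then $x\in h(y)$. It follows that $Q_T\subseteq E_T\cup S_T$, and that every
vertex of $K_x\sm Q_T$ is a terminal of $T$ or an ordinary vertex with hub $x$.

We will colour most of each $E_T$ in a single step. Suppose sets
$R_T\subseteq E_T\sm S_T$ have been chosen, and put $E_\nu=R_\nu=\varnothing$
for singleton nodes. The \emph{blocks} are the sets $R_T$ and the singletons
formed by all remaining vertices. Let $J$ be the graph obtained from $G$ by
joining, for every node $\nu$, each vertex of $S_\nu$ to all other vertices of
$K_\nu\sm R_\nu$. Set $k=\lceil\beta^{1/3}\rceil$.

\begin{lemma}\label{struct}
One can choose the sets $R_T$, a linear order of the blocks, $k$ disjoint
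transversals inside each $R_T$ (whose vertices we call the \emph{absorbers} of
$T$), and a set $Z_T$ of terminals of each $T$, so that the following hold.
\begin{itemize}
\item[(S1)] $|E_T\sm R_T|=O(1)$, and all vertices of $S_T\cup(E_T\sm R_T)$ lie
in blocks earlier than $R_T$.
\item[(S2)] Every vertex has $O(1)$ neighbours in $J$ that lie in earlier
blocks. For an absorber $y$, all of these belong to $h(y)$.
\item[(S3)] At most one of the three vertices of a heavy triple is an absorber.
\item[(S4)] For every vertex $z$, there are $O(1)$ triples $T$ such that $z$ is
a terminal of $T$ outside $Z_T$. If $z$ is an absorber, there are none.
\item[(S5)] For each $T$, either $|Z_T|\le2$ and $Z_T\cap T=\varnothing$, or
$Z_T\subseteq\{y\}\cup h(y)$ for an absorber $y$ with $h(y)\cap T=\varnothing$.
For each absorber $y$, at most $t$ triples $T$ have $Z_T=\{y\}\cup h(y)$.
\end{itemize}
\end{lemma}

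The proof is in Subsection~\ref{pf-struct}. Informally, each heavy triple will
ask its terminals to avoid a few colours. The vertices in $Z_T$ are excused, so
that no vertex gets too many requests and absorbers get none.

\subsection{Palettes for the Ordinary Vertices}

Our second lemma reserves colours for the ordinary vertices before any vertex
is coloured. It is proved in Subsection~\ref{pf-pal}.

\begin{lemma}\label{pal}
There are a constant $\gamma>0$, a partition of the ordinary vertices into
\emph{classes}, and a set of colours $P(y)$ for each ordinary vertex $y$, with
the following properties. Here $P_x$ denotes the union of the sets $P(y)$ with
$x\in h(y)$.
\begin{itemize}
\item[(P1)] If $y,z$ have a common hub and lie in different classes, then
$P(y)\cap P(z)=\varnothing$.
\item[(P2)] If $y$ lies in the class $Y$, then
$|P(y)\cap L(y)|\ge|Y|+\gamma\beta$.
\item[(P3)] For each $T$, the three sets $P_x$, $x\in T$, are pairwise
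disjoint.
\item[(P4)] Let $x\in T$, and let $A=L(y)$ or $A=(L(y)\cup L(y'))\sm L(y'')$
for some $y,y',y''\in E_T$. Then
\[|A\cap P_x|\le\frac{p_x+\eps\beta/10}{\ell}\,|A|+\beta^{1/4}.\]
\end{itemize}
\end{lemma}

By~\eqref{eq-p}, the coefficients in (P4) satisfy
\begin{equation}\label{eq-half}
\sum_{x\in T}\frac{p_x+\eps\beta/10}{\ell}\le\frac12 .
\end{equation}

\subsection{The Colouring Procedure}

Fix objects as in Lemmas~\ref{struct} and~\ref{pal}. For a given $T$, write
$(y^i_x)_{x\in T}$, $1\le i\le k$, for its transversals of absorbers. Let $U_i$
be the union and $I_i$ the intersection of the three lists $L(y^i_x)$.

For each $i$ with $|U_i|\le\ell+8\beta^{1/4}$, call the colours of $U_i\sm I_i$
\emph{protected} for $T$. There are at most
$24k\beta^{1/4}=O(\beta^{7/12})$ such colours. Delete them from $P(y)$ for
every ordinary $y$ with a hub in $T$, and hence from $P_x$ for $x\in T$. Do
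this for all $T$. Each $P(y)$ is affected by at most two triples, so
(P1)--(P4) remain true after halving $\gamma$.

Call $T$ \emph{narrow} if some set $U$ of at most $\ell+\sigma$ colours
contains $U_i$ for at least $\frac12k$ indices $i$. In that case fix such a
$U$, and call the indices with $U_i\subseteq U$ \emph{good}. Let $F_T$ be the
set of colours in $U$ that lie in $I_i$ for fewer than half of the good
indices. Every good index has $|U\sm I_i|\le3\sigma$, so double counting gives
$|F_T|\le6\sigma$. If $T$ is not narrow, put $F_T=\varnothing$.

For an absorber $y$, let $F(y)$ be the union of the sets $F_{T'}$ with
$Z_{T'}=\{y\}\cup h(y)$. By (S5), $|F(y)|\le6\sigma t$. Let $F^*_T$ be the set
of colours lying in $F(y)$ for at least $k/100$ of the $3k$ absorbers $y$ of
$T$. Then $|F^*_T|\le1800\sigma t$. We \emph{forbid} colours according to three
rules.
\begin{itemize}
\item[(R1)] A terminal of $T$ outside $Z_T$ may not use a colour of $F_T$.
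\item[(R2)] A vertex of $T$ that is not an absorber may not use a colour of
$F^*_T$.
\item[(R3)] An absorber $y$ is \emph{spoilt} if both its hubs have received
colours in $F(y)$. A spoilt absorber $y$ may not use a colour of $F(y)$.
\end{itemize}

We colour the blocks in order. By (S1), the hubs of an absorber are coloured
before it, so (R3) makes sense. When the block of $y$ is reached, let $L_0(y)$
be obtained from $L(y)$ by removing the forbidden colours and the colours of
the $J$-neighbours of $y$ in earlier blocks. By (S2) and (S4), only $O(1)$
colours are removed. There are four kinds of block.
\begin{itemize}
\item[(a)] A vertex $y$ without hubs takes any colour of $L_0(y)$.
\item[(b)] An ordinary vertex $y$ takes a colour of $L_0(y)\cap P(y)$ not yet
used in its class. This is possible by (P2).
\item[(c)] A vertex $y\in E_T\sm R_T$ takes a colour of
$L_0(y)\sm\bigcup_{x\in T}P_x$ not yet used on $E_T\sm R_T$. This is possible
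by (P4), \eqref{eq-half} and (S1).
\item[(d)] When $R_T$ is reached, the terminals of $T$ and the $O(1)$ vertices
of $Q_T\sm R_T$ are already coloured. Let $C_0$ be the set of colours on
$Q_T\sm R_T$. For $x\in T$, obtain $P'_x$ from $P_x$ by removing the colours of
all terminals of $T$, and then adding the colours of those terminals that lie
in $K_x$. For $y\in R_T$ with $h(y)=\{u,v\}$, put
\[L'(y)=L_0(y)\sm(C_0\cup P'_u\cup P'_v).\]
Give the vertices of $R_T$ distinct colours from the lists $L'$.
\end{itemize}
We show in the next subsection that (d) can always be carried out.

\begin{claim}
If the procedure is completed, it produces a $\Sigma$-colouring.
\end{claim}

\begin{proof}
The colouring is proper on $J$, and hence on $G$. Let $y,z\in K_x$ be distinct,
and let $\nu$ be the node containing $x$.

Suppose $y\in R_\nu$, so that $x\in h(y)$. If $z\in Q_\nu$, or if $z$ is a
terminal of $\nu$, then step (d) gives $y$ a colour different from that of $z$.
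Otherwise $z$ is ordinary with hub $x$, so its colour is in $P_x$. Moreover,
$z$ is adjacent in $J$ to all terminals of $\nu$. Thus its colour is in $P'_x$,
whether it is coloured before or after $y$, and $y$ avoids $P'_x$.

Now suppose $y,z\notin R_\nu$. If one of them is in $S_\nu$, they are adjacent
in $J$. Otherwise both have $x$ as a hub, and each is ordinary or lies in
$E_\nu\sm R_\nu$. Their colours differ by (b), (c) and (P1).
\end{proof}

\subsection{Colouring a Heavy Triple}

Suppose the procedure has reached $R_T$. The terminals of $T$ are pairwise
adjacent in $J$, so they have distinct colours. Together with (P3), this shows
that the three sets $P'_x$ are pairwise disjoint.

Let $Z$ be the set of terminals of $T$ whose colour is in $F_T$. By (R1),
$Z\subseteq Z_T$. By (S5) and (R3), $|Z|\le2$. Choose $x_0\in T$ so that
$\lambda=|Z\sm K_{x_0}|$ is as small as possible. Then $\lambda\le1$, and
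$\lambda=1$ only if $|Z|=2$.

\begin{claim}\label{count}
In cases (C2)--(C5) we have $|Q_T|+\lambda\le\ell$.
\end{claim}

\begin{proof}
Case (C2) is immediate. Let $D$ be the set of vertices lying in an odd number
of the sets $K_x$, $x\in T$. Then $Z\subseteq D$ and
\[2|Q_T|+|D|=\sum_{x\in T}|K_x|\le3\beta+3 .\]
In case (C3) it suffices that $|D|\ge|Z|\ge2\lambda$.

In case (C4), some vertex has even degree in $G[T]$, and this vertex lies in
$D$. If $Z$ meets $T$, then by (S5) there is an absorber $y\in T$ with
$Z\subseteq\{y\}\cup h(y)\subseteq K_y$, so $\lambda=0$. Hence
$|D|\ge1+2\lambda$ in any event.

In case (C5), the vertices of $T$ lie in no $\Sigma$-set. So they all belong to
$D$, and none is an absorber. By (S5), $Z\cap T=\varnothing$, and hence
$|D|\ge3+2\lambda$.
\end{proof}

In particular, $|R_T|+|C_0|\le|Q_T|\le\ell$ in all five cases. Suppose step (d)
fails. By Hall's Theorem there is a set $X\subseteq R_T$ with $|L'(X)|<|X|$,
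where $L'(X)=\bigcup_{y\in X}L'(y)$.

\begin{claim}\label{large}
We have $|R_T\sm X|<4\beta^{1/4}$. For every transversal contained in $X$, the
union of its three lists $L(y_x)$ has at most $\ell+8\beta^{1/4}$ colours.
\end{claim}

\begin{proof}
Write $T=\{u,v,w\}$. By (P4), a vertex $y\in R_T$ with hubs $u,v$ has
\[|L'(y)|\ge\ell-p_u-p_v-\tfrac15\eps\beta-2\beta^{1/4}-O(1)
\ge\tfrac54\beta-p_u-p_v .\]
The side of $y$ has $2\beta-p_u-p_v-|E_T|<\frac34\beta-p_u-p_v$ vertices, so
$X$ is not contained in one side. Suppose $X$ meets exactly two sides, say
those with hubs $u,v$ and $u,w$, where $p_v\le p_w$. Then $p_v<\frac14\beta$
by~\eqref{eq-p}, so $|L'(X)|>\beta-p_u\ge|X|$, a contradiction.

Hence $X$ contains a transversal. Take any such transversal $(y_x)_{x\in T}$,
let $A$ be the union of its lists, and write $|A|=\ell+s$. A colour of $A$
lying in no $P_x$ is not lost to the palettes. A colour of $P_x\cap L(y_x)$ is
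not lost to them at $y_x$, by (P3). So, with $O(1)$ exceptions, every colour of
$A\sm L'(X)$ lies in $P_x\cap(A\sm L(y_x))$ for some $x\in T$. Since
$|A\sm L(y_x)|=s$, (P4) and~\eqref{eq-half} give
\[\ell+\tfrac12s-4\beta^{1/4}\le|L'(X)|<|X|\le|R_T|\le\ell .\]
Both assertions follow.
\end{proof}

Call an index $i$ \emph{live} if the three absorbers $y^i_x$ lie in $X$ and
none of them is spoilt. By (S3), every absorber of $T$ has a hub to which (R2)
applies. The colour of such a hub lies in $F(y)$ for fewer than $k/100$
absorbers $y$ of $T$. So at most $3k/100$ absorbers of $T$ are spoilt. With
Claim~\ref{large}, this shows that fewer than $\frac14k$ indices are not live.

\begin{claim}\label{lost}
Let $i$ be live and $\alpha\in U_i\sm(C_0\cup L'(X))$. Then for some $x\in T$,
the colour $\alpha$ is used on a terminal of $T$ in $K_x$, and
$\alpha\notin L(y^i_x)$. In particular, $I_i\sm C_0\subseteq L'(X)$.
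\end{claim}

\begin{proof}
Let $y$ be one of the three absorbers, with hubs $u,v$. No colour is forbidden
for $y$, and its only possible earlier $J$-neighbours are $u$ and $v$. Each of
these lies in $Q_T\sm R_T$ or is a terminal, so their colours lie in
$C_0\cup P'_u\cup P'_v$. Hence $L'(y)=L(y)\sm(C_0\cup P'_u\cup P'_v)$.

It follows that $\alpha\in P'_x$ for some $x\in T$. This $x$ is unique, so
$\alpha\notin L'(y^i_x)$ forces $\alpha\notin L(y^i_x)$. Thus
$\alpha\in U_i\sm I_i$, and $\alpha$ is protected by Claim~\ref{large}.
Therefore $\alpha\in P'_x\sm P_x$, and it is the colour of a terminal in $K_x$.
\end{proof}

In case (C1) we have $|I_i|=\ell$, so $|L'(X)|\ge\ell-|C_0|\ge|R_T|$. If $T$ is
not narrow, then the sets $U_i$ with $i$ live together contain more than
$\ell+\sigma$ colours. There are at most $\sigma$ terminals, so
Claim~\ref{lost} again gives $|L'(X)|\ge\ell-|C_0|\ge|R_T|$.

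It remains to treat a narrow $T$ in cases (C2)--(C5). Choose a good live index
$i$, and consider a colour $\alpha\in L(y^i_{x_0})\sm(C_0\cup L'(X))$. If
$\alpha\notin F_T$, then $\alpha\in I_j$ for at least $\frac14k$ indices $j$.
One of these is live, contradicting Claim~\ref{lost}. So $\alpha\in F_T$. By
Claim~\ref{lost}, $\alpha$ is the colour of a terminal in some $K_x$ with
$x\ne x_0$, and this terminal lies in $Z\sm K_{x_0}$. Hence there are at most
$\lambda$ such colours $\alpha$, and Claim~\ref{count} yields
\[|L'(X)|\ge\ell-\lambda-|C_0|\ge|Q_T|-|C_0|\ge|R_T| .\]
In every case we have contradicted the choice of $X$. So step (d) succeeds, and
Proposition~\ref{main} follows.\qed

\section{Proofs of the Two Lemmas}\label{sec-lemmas}

\subsection{Proof of Lemma~\ref{struct}}\label{pf-struct}

Let $\rho(\nu)$ be the smallest vertex of the node $\nu$. Any two vertices of a
heavy triple $T$ have more than $\frac14\beta$ common neighbours in $E_T$, all
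larger than $\rho(T)$. This gives the following.

\begin{claim}\label{walk}
Let $\nu$ be a node and $y,z\in K_\nu$. There is a walk of length at most $3$
from $y$ to $\rho(\nu)$ in which all vertices after the first are at least
$\rho(\nu)$. There is a walk of length at most $4$ from $y$ to $z$ in which all
inner vertices are at least $\rho(\nu)$. In both walks, the vertices concerned
can be chosen outside any given heavy triple $T\ne\nu$.
\end{claim}

\paragraph{The blocks.}
For $y\in V$ define
\[\tau(y)=\min\{\rho(\nu)\mid y\in S_\nu\cup E_\nu\},\qquad\text{and put}\qquad
R_T=\{y\in E_T\sm S_T\mid\tau(y)=\rho(T)\}.\]
Since $y\in S_y$, we have $\tau(y)\le y$. So by Claim~\ref{walk} there is a
walk of length at most $3$ from $y$ to $\tau(y)$ whose smallest vertex is
$\tau(y)$. The vertices $y$ with $\tau(y)=\rho(\nu)$ lie in $S_\nu\cup R_\nu$.
Hence each value of $\tau$ is taken on at most $\sigma+1$ blocks. Order the
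blocks by increasing $\tau$, placing $R_T$ last among the blocks with value
$\rho(T)$.

The vertices of $S_T\cup E_T$ have $\tau\le\rho(T)$, so those outside $R_T$
precede $R_T$. Let $y\in E_T\sm R_T$. Then $y\in S_\nu$ for the node with
$\rho(\nu)=\tau(y)$. Walking from $\rho(T)$ to $y$ and on to $\tau(y)$ shows
that $\rho(\nu)\in W(\rho(T))$. So $|E_T\sm R_T|\le C\sigma$, and (S1) holds.

Let $z$ be a $J$-neighbour of $y$ in an earlier block, so that
$\tau(z)\le\tau(y)\le y$. If $yz\notin E(G)$, then the edge comes from a node
$\nu$ with $y,z\in K_\nu$ and one of them in $S_\nu$, whence
$\rho(\nu)\ge\tau(z)$. In either case there is a walk of length at most $4$
from $y$ to $z$ with no vertex smaller than $\tau(z)$. Thus $\tau(z)\in W(y)$,
and such vertices $z$ occupy $O(1)$ blocks.

Suppose one of these blocks is $R_T$, and $z\in R_T$. By (S1), $y\notin T$. The
node $T$ contributes no edge of $J$ at $z$, so the walk from $y$ to $z$ can be
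taken in $G-T$. By Lemma~\ref{ball}, each side of $T$ contains at most $4t$
such vertices $z$. This proves the first part of (S2).

\paragraph{The absorbers.}
For $y\in R_T$, let $B(y)$ be the set of vertices within distance $7$ of $y$ in
$G-h(y)$. By Lemma~\ref{ball},
\begin{equation}\label{eq-B}
\text{any vertex lies in $B(y)$ for at most $21t$ vertices $y\in R_T$.}
\end{equation}
Call $y\in R_T$ a \emph{candidate} if $B(y)$ is disjoint from
$S_T\cup W(\rho(T))$. By~\eqref{eq-B} and (S1), all but $O(1)$ vertices of
$E_T$ are candidates. For a candidate $y$,
\begin{equation}\label{eq-big}
\text{all vertices of $B(y)$ are larger than $\rho(T)$.}
\end{equation}
Otherwise, take a shortest path in $G-h(y)$ from $y$ to a vertex
$z\le\rho(T)$. Preceding it by a walk from $\rho(T)$ to $y$ as in
Claim~\ref{walk} shows that $z\in W(\rho(T))$, a contradiction.

For a candidate $y$, the set $B(y)$ avoids $T$, so it is also the ball of
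radius $7$ in $G-T$. Thus the relation $y'\in B(y)$ is symmetric on the
candidates in $R_T$. By~\eqref{eq-B} we can greedily choose $k$ candidates from
each side, so that none of the $3k$ chosen vertices lies in the ball of
another. Group them into $k$ transversals. These are the absorbers of $T$.

Let $y$ be an absorber of $T$, and let $z\notin h(y)$ be a $J$-neighbour of
$y$. The edge $yz$ does not come from the node $T$, so by Claim~\ref{walk},
\begin{equation}\label{eq-near}
\text{$z$ is within distance $4$ of $y$ in $G-h(y)$.}
\end{equation}
In particular $z\in B(y)$, and so $z\notin S_T$. If $z$ were in an earlier
block, we would have $\tau(z)=\rho(\nu)<\rho(T)$ for a node $\nu\ne T$ with
$z\in K_\nu$. Claim~\ref{walk} would then give $\rho(\nu)\in B(y)$,
contradicting~\eqref{eq-big}. This completes the proof of (S2).

By~\eqref{eq-near}, two absorbers of the same triple are not adjacent in $J$.
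Together with (S2), this gives:

\begin{claim}\label{two}
If two absorbers are adjacent in $J$, then they lie in different blocks, and
the earlier one is a hub of the later one.
\end{claim}

The vertices of $T$ are pairwise adjacent in $J$. If two of them were
absorbers, one would have a hub in $T$ and would therefore lie in $R_T$. But
$T\subseteq S_T$ is disjoint from $R_T$. This proves (S3).

\paragraph{The sets $Z_T$.}
If some terminal of $T$ is an absorber, let $y$ be such a terminal in the
latest possible block. By Claim~\ref{two}, all other such terminals lie in
$h(y)$. Since $y\notin Q_T$, it is an absorber of a different triple, so
$h(y)\cap T=\varnothing$. Define $Z_T$ as follows.
\begin{itemize}
\item[(i)] If no terminal of $T$ is an absorber, take the two smallest
terminals outside $T$ (all of them, if there are fewer than two).
\item[(ii)] If $y\in T$, or if $h(y)$ contains a terminal of $T$, take all
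terminals of $T$ in $\{y\}\cup h(y)$.
\item[(iii)] Otherwise, take $y$ and the smallest terminal outside
$T\cup\{y\}$, if there is one.
\end{itemize}
Then $Z_T$ contains every terminal that is an absorber, and has one of the
forms required in (S5).

\begin{claim}\label{three}
Any three distinct vertices lie together in $K_T\sm T$ for fewer than $t$ heavy
triples~$T$.
\end{claim}

\begin{proof}
Suppose there are $t$ such triples. To each $T$ add two vertices from different
sides of $E_T$, avoiding the three given vertices and all $t$ triples. This
gives $t$ disjoint connected sets, each adjacent to all three vertices, and
hence a $K_{3,t}$-minor.
\end{proof}

A vertex belongs to at most one heavy triple, so the second part of (S5)
follows.

For (S4), fix a vertex $z$, and let $\mathcal Y$ be the set of absorbers $y$
with $z\in B(y)$. If $y\in\mathcal Y$ is an absorber of $T'$, then
\eqref{eq-big} and Claim~\ref{walk} give $\rho(T')\in W(z)$. So
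$|\mathcal Y|\le21tC$ by~\eqref{eq-B}. Let $\Omega$ consist of $W(z)$, the
vertices of $\mathcal Y$, and the hubs of the vertices of $\mathcal Y$. Then
$|\Omega|=O(1)$.

Consider the triples $T$ for which $z$ is a terminal outside $Z_T$. If
$\rho(T)\le z$, then $\rho(T)\in W(z)$, so there are at most $C$ such triples.
At most $|\mathcal Y|$ triples meet $\mathcal Y$. Let $T$ be any of the
remaining ones. Then $z<\rho(T)$, so $z\notin T$, and by Claim~\ref{walk} every
terminal of $T$ smaller than $z$ lies in $W(z)$.

We check that $Z_T$ contains two vertices of $\Omega\sm T$. In case (i), it
consists of two terminals outside $T$ that are smaller than $z$. In cases (ii)
and (iii), $z$ is a $J$-neighbour of $y$ outside $h(y)$. So $y\in\mathcal Y$
by~\eqref{eq-near}, and hence $y\notin T$. The second vertex is a hub of $y$ in
case (ii), and a terminal smaller than $z$ in case (iii).

Applying Claim~\ref{three} to $z$ and these two vertices shows that there are
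at most $t|\Omega|^2$ remaining triples. This proves (S4) and the lemma.\qed

\subsection{Proof of Lemma~\ref{pal}}\label{pf-pal}

We use Hoeffding's inequality and the symmetric Lov\'asz Local Lemma
(see~\cite{MR}), and the following classical case of the Goldberg--Seymour
Conjecture. (The full conjecture is proved in~\cite{CJZ}.)

\begin{theorem}[Goldberg~\cite{Gol}, Andersen~\cite{And}]\label{gold}
If a multigraph has maximum degree at most $d$, and no set of at most three
vertices spans more than $\frac54d$ edges, then its chromatic index is at most
$\frac54d+1$.
\end{theorem}

The next lemma turns an edge-colouring into a random matching with only local
dependence. Rounding along short pieces of paths and cycles is familiar from
distributed algorithms; see, for example, Fischer~\cite{Fis}.

\begin{lemma}\label{local}
Let $m=2^j\ge2$ and $0<\eta<1$, and let $H$ be a multigraph with chromatic
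index at most $m$. There is a random matching $M$, determined by independent
random variables $(\xi_e)_{e\in E(H)}$, such that
$(1-\eta)/m\le\Pr(e\in M)\le1/m$ for each edge $e$. Whether $e\in M$ depends
only on the variables of edges within distance $r$ of $e$, where $r$ depends
only on $m$ and $\eta$.
\end{lemma}

\begin{proof}
Put $\theta=\eta/(2j)$ and choose $b$ with $2(1-\theta)^b\le\theta$. Start with
a partition of $E(H)$ into $m$ matchings, some possibly empty. In each of $j$
rounds, pair up the current matchings in a predetermined way, and merge each
pair as follows.

The union of the pair consists of paths and even cycles. Delete each edge
independently with probability $\theta$, and then delete all components with
more than $2b$ edges. In each remaining component keep the edges of just one of
the two matchings. Choose which one by a fair coin attached to the first edge
of the component, in a fixed order of $E(H)$.

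An edge present at the start of a round is lost in the two deletions with
probability at most $\theta+2(1-\theta)^b\le2\theta$. So it survives the round
with probability between $\frac12(1-2\theta)$ and $\frac12$. This gives the
stated bounds for the final matching $M$. Let $\xi_e$ record the random choices
attached to $e$ in all rounds. Each round looks only a distance $2b+1$ from an
edge, so we can take $r=j(2b+1)$.
\end{proof}

Set $\eta=\eps/100$, $q=\lceil6C/\eta\rceil$ and $\delta=\eta/q$. Let $m$ be
the least power of two with $m\ge2/(\eta\delta)$.

\paragraph{The classes.}
A \emph{bundle} is a non-empty set consisting of all ordinary vertices with a
given pair of hubs. It is \emph{thick} if it has at least $\delta\beta$
vertices, and \emph{thin} otherwise. The smaller hub of a thin bundle is its
\emph{head} and the larger is its \emph{tail}. If the tail is $x$, then the
head lies in $W(x)$. So each vertex is the tail of at most $C$ thin bundles.

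The \emph{pool} of a vertex $x$ consists of the vertices in thin bundles with
head $x$, and the vertices $y$ with $h(y)=\{x\}$. Let $a_x$ be its size, and
put $w_x=a_x+\eta\beta$. We split the pool into $q$ \emph{groups}
$(x,1),\dots,(x,q)$, some possibly empty. Insert the thin bundles and the
remaining single vertices one at a time, each into a smallest permitted group.
The only restriction is that two bundles with tails in the same node may not
share a group. At least $q-2$ groups are always permitted, so every group ends
with size at most
\[\frac{a_x}{q-2}+\delta\beta\le(1+\eta)\frac{w_x}{q}.\]

The classes are the thick bundles and the groups. A group is a \emph{guest} of
a node $\nu$ if it contains a thin bundle with tail in $\nu$. Each node has at
most $3C$ guests.

\paragraph{An auxiliary multigraph.}
Give each thick bundle a weight equal to its size, and give the pool of $x$ the
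weight $w_x$. An object of weight $w$ will be represented by
$f(w)=\lceil(1+6\eta)wm/\ell\rceil$ edges of a multigraph $H$. All weights are
at least $\delta\beta$, so $wm/\ell\ge1/\eta$ and $f(w)\le(1+7\eta)wm/\ell$.

The vertices of $H$ are the nodes, together with some new leaves. The edges
representing a thick bundle join the two nodes containing its hubs. The edges
representing the pool of $x$ join the node of $x$ to distinct new leaves.

The total weight at a singleton node is at most $(1+\eta)\beta$. At a heavy
triple it is at most $(\frac12+3\eta)\beta$, by~\eqref{eq-p}. So $H$ has
maximum degree at most $d=(1+9\eta)\beta m/\ell$.

The thick bundles among any three nodes have total weight at most
$\frac54\beta$. For three singletons, this holds because they do not form a
heavy triple. If one of the nodes is a heavy triple, the weight is at most
$\frac12(\beta+\beta+\frac12\beta)$. Three vertices of $H$ that include a new
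leaf span at most $d$ edges. By Theorem~\ref{gold}, the chromatic index of $H$
is at most
\[\tfrac54d+1\le\frac{\frac54(1+9\eta)}{\frac54+100\eta}\,m+1
\le(1-\eta)m+1\le m .\]

\paragraph{The random palettes.}
Independently for each colour $\alpha$ appearing in the lists, take a random
matching $M_\alpha$ of $H$ as in Lemma~\ref{local}. Also take independent
uniform labels $\phi_x(\alpha)\in\{1,\dots,q\}$ for all $x\in V$.

A thick bundle is \emph{active} for $\alpha$ if one of its edges is in
$M_\alpha$. A group $(x,i)$ is \emph{active} for $\alpha$ if an edge of the
pool of $x$ is in $M_\alpha$ and $\phi_x(\alpha)=i$. For an ordinary vertex $y$
in the class $Y$, put $\alpha$ in $P(y)$ if
\begin{itemize}
\item $Y$ is active for $\alpha$, and
\item $\phi_x(\alpha)\ne i$ for every group $(x,i)\ne Y$ that is a guest of a
node meeting $h(y)$.
\end{itemize}

\begin{claim}
Properties (P1) and (P3) hold for every outcome.
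\end{claim}

\begin{proof}
Let $y,z$ be ordinary vertices, each with a hub in the node $\nu$, and let
$\alpha\in P(y)\cap P(z)$. We show that they lie in the same class. If either
class is a guest of $\nu$, this follows from the second condition above.
Otherwise both classes are active through edges of $M_\alpha$ incident with
$\nu$. These edges coincide. So $y$ and $z$ lie in the same thick bundle, or in
the same pool, and in the latter case the label determines the group. This
gives (P1).

For (P3), let $\nu=T$. Two vertices of one class cannot have different hubs in
$T$. This is clear for a thick bundle, and for a group $(x,i)$ with $x\in T$,
since an ordinary vertex has at most one hub in $T$. For the other groups it
follows from the restriction on tails.
\end{proof}

Let $y$ lie in the class $Y$. Put $\bar w=|Y|$ if $Y$ is a thick bundle, and
$\bar w=w_x/q$ if $Y$ is a group $(x,i)$. In both cases $\bar w\ge\delta\beta$
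and $|Y|\le(1+\eta)\bar w$. The edges representing one object share a vertex,
so at most one of them is in $M_\alpha$. Hence $Y$ is active for $\alpha$ with
probability at least $(1-\eta)(1+6\eta)\bar w/\ell$. Given this, the second
condition fails with probability at most $6C/q\le\eta$. The expectation of
$|P(y)\cap L(y)|$ is therefore at least
\[(1-\eta)^2(1+6\eta)\bar w\ge(1+3\eta)\bar w\ge|Y|+2\eta\delta\beta .\]
Put $\gamma=\eta\delta$. Different colours are independent, so by Hoeffding's
inequality (P2) fails for $y$ with probability at most $\exp(-\gamma^2\beta)$.

Next let $x\in T$. The thick bundles with hub $x$ and the pool of $x$ have
total weight at most $p_x+\eta\beta$. The thin bundles with tail $x$ lie in at
most $C$ groups. Using $p_x<\frac12\beta$ and $\ell\le2\beta$, we get
\[\Pr(\alpha\in P_x)\le(1+7\eta)\frac{p_x+\eta\beta}{\ell}+\frac Cq
\le\frac{p_x+5\eta\beta}{\ell}\le\frac{p_x+\eps\beta/10}{\ell}-\eta .\]
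By Hoeffding's inequality, (P4) fails for $x$ and a given non-empty set $A$
with probability at most
\[\exp\bigl(-2(\eta|A|+\beta^{1/4})^2/|A|\bigr)\le\exp(-8\eta\beta^{1/4}).\]

It remains to bound the dependence among these bad events. Regard each function
$\phi_x$ as one variable. For each edge $e$ of $H$, regard the copies of
$\xi_e$ for all colours as one variable. As $H$ has maximum degree at most $m$,
each set $P(y)$ depends on $O(1)$ variables, and the variable of an edge
influences $O(\beta)$ sets $P(y)$. The groups of $x$ are guests of at most
$\beta$ nodes in total, so $\phi_x$ influences $O(\beta^2)$ sets $P(y)$.

Each bad event is determined by at most $\beta$ sets $P(y)$, and each $P(y)$ is
involved in $O(\beta^3)$ bad events. So a bad event shares variables with
$O(\beta^6)$ others. For large $\beta$, the Local Lemma gives an outcome in
which no bad event occurs. This proves the lemma.\qed

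\section{Proof of Theorem~\ref{th3}}\label{sec-ex}

By \emph{linking} two vertices $n$ times we mean adding $n$ new vertices
adjacent to just those two, and putting them in the $\Sigma$-sets of both. All
$\Sigma$-sets are empty unless stated otherwise.

\medskip\noindent
(a) Take a triangle $uvw$, and put $v$ in $\Sigma(u)$, $w$ in $\Sigma(v)$ and
$u$ in $\Sigma(w)$. If $\beta$ is odd, link each pair $\frac12(\beta-1)$ times.
If $\beta$ is even, link the three pairs $\frac12\beta$, $\frac12\beta-1$ and
$\frac12\beta-1$ times. The graph is planar, the width is $\beta$, and there
are $\lceil\frac32\beta\rceil+1$ vertices. Each lies in two of $K_u,K_v,K_w$,
so any two of them conflict.

\medskip\noindent
(b) Arrange five vertices cyclically, and link each consecutive pair
$\frac12\beta$ times. The largest cliques of the conflict graph are the sets
$K_x$ of these five vertices, which have size $\beta+1$. A colour can be used
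on at most two of the $\frac52\beta$ linking vertices.

\medskip\noindent
(c) Let $\beta=2n+1$ with $n\ge2$. Take two vertices $z_1,z_2$ with disjoint
lists of size $3n$. Take also a set $A$ of $3n-2$ new colours, and one more new
colour $c$. For each pair $(a,b)\in L(z_1)\times L(z_2)$, add three new
vertices $u,v,w$ and link each pair of them $n$ times. Add the edges $z_1u$ and
$z_2v$, and put $z_1$ in $\Sigma(u)$ and $z_2$ in $\Sigma(v)$.

These pieces can be drawn side by side between $z_1$ and $z_2$, so the graph is
planar. A clique of the conflict graph either lies in one set $K_x$, of size at
most $2n+2$, or consists of linking vertices of one piece. Hence
$\omega(G;\Sigma)=3n$.

In the piece for $(a,b)$, give the vertices linking $uv$, $uw$ and $vw$ the
lists $A\cup\{a,b\}$, $A\cup\{a,c\}$ and $A\cup\{b,c\}$, respectively. Give
$u,v,w$ any lists of size $3n$. If $z_1$ and $z_2$ get the colours $a$ and $b$,
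then the $3n$ linking vertices of this piece need distinct colours from
$A\cup\{c\}$, which has only $3n-1$ elements. So $\ch(G;\Sigma)>3n$.\qed

\section{Concluding Remarks}\label{sec-concl}

\subsection{Comparison with Earlier Proofs}

Viewing most vertices as edges of a multigraph is the idea of Havet \emph{et
al.}~\cite{HHMR}, developed further in~\cite{AEH}. Lu and Wang~\cite{LW}
reached an exact bound by treating dense triangles of this multigraph
separately, which leaves room to apply Kahn's theorem~\cite{Kahn}. Our heavy
triples play the same role, and the parity count in case (C4) of
Claim~\ref{count} has a counterpart in their work. They deal with a dense
triangle by exchanging two colours inside faces of a plane graph, an operation
that is not available with lists. Here that work is done by the absorbers and
the rules (R1)--(R3).

All three earlier proofs find a reducible configuration in a minimal
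counterexample. We instead share out colours over the whole graph in advance,
which is what gives the threshold $\frac54$. Choosing an independent random
matching for each colour is an idea from Kahn's proof~\cite{Kahn}. Since our
classes are large, a single round suffices, and neither his theorem nor
hardcore distributions are needed.

\subsection{Open Problems}

Let $\kappa$ be the largest size of $\Sigma(u)\cap\Sigma(v)$ over distinct
vertices $u,v$, and let $\beta=\Delta(G;\Sigma)$. A second conjecture
in~\cite{AEH} states that $\ch(G;\Sigma)\le\beta+\kappa+O(1)$ on a fixed
surface. For any three vertices we have
$|Q_{\{u,v,w\}}|\le|K_u|+|K_v\cap K_w|\le\beta+\kappa+3$. So case (C2) gives
$\ch(G;\Sigma)\le\beta+\kappa+4$ whenever $\beta$ is large and
$\kappa\ge(\frac14+\eps)\beta$. Our argument does not decide the conjecture for
smaller $\kappa$.

The example for Theorem~\ref{th3}(c) has vertices lying in about
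$\frac94\beta^2$ of the sets $\Sigma(x)$, which cannot happen when
$\Sigma\equiv N_G$. Can the term $+1$ in Theorem~\ref{th2} be dropped for
squares?

Finally, we have not tried to optimise the lower bounds on $\beta$, and the
proof makes them very large. It does not address the conjectures of Wegner and
Borodin for small $\Delta$ and $\Delta^*$.

\end{document}
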